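\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title[The Toda lattice with almost Mathieu initial data]{On the almost periodicity of the Toda lattice with almost Mathieu initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Toda lattice started from a subcritical almost Mathieu operator with coupling $\lambda$ and arbitrary irrational frequency $\alpha$.
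We prove that the solution is almost periodic in time if $|\lambda|<e^{-\beta(\alpha)}$ and is not if $e^{-\beta(\alpha)}<|\lambda|<1$.
This locates the transition for the discrete Deift conjecture in this family, where the conjecture was known for $\beta(\alpha)=0$ and for small couplings.
The same threshold governs the Parreau--Widom condition and the Direct Cauchy Theorem on the resolvent set.
The proof adapts Takase's separation argument for labeled gaps to the heights of the Green function, and establishes a transport law at the band edges of periodic approximants.
\end{abstract}
\maketitle

\section{Introduction}
\noindent
The \textit{Toda lattice} is the system
\[
\dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2),\qquad n\in\Z.
\]
It is equivalent to the Lax equation $\dot J=[B,J]$ on $\ell^2(\Z)$, where
\[
(Ju)_n=a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1},\qquad (Bu)_n=a_nu_{n+1}-a_{n-1}u_{n-1}.
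\]
Bounded initial data have a unique global bounded solution, and $J(t)$ is unitarily equivalent to $J(0)$ \cite{Te}.
We write $J_\theta(t)$ for the solution that starts from the \textit{almost Mathieu operator}
\[
(H_\theta u)_n=u_{n+1}+u_{n-1}+2\lambda\cos(2\pi(\theta+n\alpha))u_n .
\]
Here $\theta\in\TT=\R/\Z$ and $\alpha$ is irrational, so the spectrum $\Sigma$ does not depend on $\theta$.
If $p_m/q_m$ are the convergents of $\alpha$, define
\[
\beta(\alpha)=\limsup_{m\to\infty}\frac{\log q_{m+1}}{q_m}\in[0,\infty].
\]

P.~Deift in 2008 \cite{De} asked whether almost periodic initial data for the KdV equation produce solutions that are almost periodic in time.
I.~Binder, D.~Damanik, M.~Goldstein, and M.~Lukic \cite{BDGL} confirmed this for small analytic quasiperiodic data with Diophantine frequencies.
They asked about the Toda analog in the subcritical regime, and in particular about $H_\theta$ with $0<|\lambda|<1$.
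After partial progress in \cite{BDLV}, the following answer was obtained in 2017.

\begin{thm}[M.~Leguil, J.~You, Z.~Zhao, Q.~Zhou \cite{LYZZ}]
If $\beta(\alpha)=0$ and $0<|\lambda|<1$, then $t\mapsto J_\theta(t)$ is almost periodic in operator norm for every $\theta$.
\end{thm}

\noindent
Their proof shows that $\Sigma$ is homogeneous in the sense of Carleson and then applies a theorem of V.~Vinnikov and P.~Yuditskii \cite{ViY}.
W.~Liu and Y.~Shi \cite{LS} extended homogeneity to finite $\beta(\alpha)$, for couplings that are sufficiently small depending on $\beta(\alpha)$.
Our main theorem answers the question for every irrational frequency and every subcritical coupling other than $|\lambda|=e^{-\beta(\alpha)}$.

\begin{thm}\label{thm:main}
Let $\alpha$ be irrational and $0<|\lambda|<1$.
\begin{enumerate}[(i)]
\item If $|\lambda|<e^{-\beta(\alpha)}$, then $t\mapsto J_\theta(t)$ is almost periodic in operator norm for every $\theta$.
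\item If $|\lambda|>e^{-\beta(\alpha)}$, then it is almost periodic in operator norm for no $\theta$. Moreover, for a residual set of $\theta$, at least one of the scalar functions $a_n(t)$, $b_n(t)$ is not almost periodic.
\end{enumerate}
\end{thm}

Inverse spectral theory for infinite-gap sets rests on the Parreau--Widom condition and the Direct Cauchy Theorem (DCT), both recalled in subsection~\ref{sub:widom}.
A.~Avila, Y.~Last, M.~Shamis, and Q.~Zhou \cite{ALSZ} showed that the former fails when $e^{-\beta(\alpha)/3}<|\lambda|<1$.
We find the exact threshold for both.

\begin{thm}\label{thm:widom}
Let $\alpha$ be irrational and $0<|\lambda|<1$.
If $|\lambda|<e^{-\beta(\alpha)}$, then $\Sigma$ satisfies the Parreau--Widom condition and DCT holds in $\overline{\CC}\setminus\Sigma$.
If $|\lambda|>e^{-\beta(\alpha)}$, then the Parreau--Widom condition fails.
\end{thm}

The positive statements grow out of A.~Takase's estimate of the Newhouse thickness of $\Sigma$ \cite{Ta}; a related argument gives homogeneity in \cite{LYZZ}.
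In that estimate a long gap must have a small label, and small labels give well separated values of the integrated density of states.
Hölder continuity then keeps long gaps away from one another.
We apply the same reasoning to the \textit{height} of a gap, which is the maximum of the Green function on it, and we do so one continued fraction scale at a time.
Log-Hölder continuity then suffices, and the conclusion is DCT instead of thickness (Lemma~\ref{lem:dct}).
The gap estimates quoted in \cite{Ta} need a Diophantine frequency, so we prove a substitute (Lemma~\ref{lem:tail}).

The negative statement has a different source.
Let $p/q$ be a convergent and $h=|q\alpha-p|$.
The band edges of the periodic approximant oscillate with $\theta$, and $H_\theta$ runs through this oscillation on the length scale $1/h$.
This displaces about $\lambda^q/h$ states.
At time zero the contributions of the $2q$ edges cancel.
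We show that they travel at different speeds, so the cancellation is eventually lost.

Some related results, sources, and open questions follow.
\begin{enumerate}[(a)]
\item
A.~Chapouto, R.~Killip, and M.~Vi\c{s}an \cite{CKV} disproved the unrestricted Deift conjecture for KdV with rough data.
Smooth limit-periodic counterexamples for KdV and NLS are constructed in the recent preprint \cite{LP}.
The data in Theorem~\ref{thm:main}(ii) consist of a single cosine, of arbitrarily small amplitude when $\beta(\alpha)=\infty$.
D.~Damanik, L.~Li, and N.~Strungaru \cite{DLS} propose a version of the conjecture with Weyl almost periodicity. We do not know whether it holds for these data.
\item
The threshold coincides with the transition between singular continuous and pure point spectrum for the dual operator \cite{AYZ,JL}.
We use neither that result nor almost reducibility.
\item
Several devices are borrowed.
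Lagrange interpolation of determinants comes from \cite{Ji}, the Cayley--Hamilton argument from \cite{Go}, and the focus on the edge zones of periodic approximants from \cite{ALSZ}.
The factorization that linearizes the flow follows \cite{DLT,ViY}.
Proving DCT along a well chosen exhaustion is classical in spirit; compare \cite{Pr,Ha}.
The speeds are those of Whitham modulation theory \cite{FFM}, and their ordering is the Toda counterpart of \cite{Le}.
\item
We leave open the case $|\lambda|=e^{-\beta(\alpha)}$, and the corresponding threshold for general subcritical analytic potentials.
\end{enumerate}
Section~\ref{sec:prelim} collects background.
Section~\ref{sec:main} deduces both theorems from two lemmas, which are proved in sections~\ref{sec:tail} and~\ref{sec:neg}.

\section{Preliminaries}\label{sec:prelim}
\noindent
Shifting $\theta$ by $1/2$ changes the sign of $\lambda$, so we assume $0<\lambda<1$.
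The symbol $\EE$ denotes integration over $\theta\in\TT$.
Standard facts on ergodic operators are in \cite{DF}, and those on Jacobi matrices and the Toda flow are in \cite{Te}.

\subsection{Continued Fractions}
Throughout, $p/q$ is a convergent of $\alpha$ with $q$ large, $q'$ is the next denominator, and $h=|q\alpha-p|\in[1/(2q'),1/q']$.
Constants $C,c>0$ do not depend on $q$.
We write $X\lesssim Y$ if $X\le e^{o(q)}Y$ as $q\to\infty$, uniformly in the remaining variables.
One has
\begin{equation}\label{eq:sep}
\dist(k\alpha,\Z)\ge \tfrac1{2q}\quad(0<|k|<q),\qquad \dist(k\alpha,\Z)\ge h\quad(0<|k|<q').
\end{equation}
By \cite[Lemma 9.7]{AJ}, for real $x$ the product of the numbers $|2\sin\pi(x+j\alpha)|$, $0\le j<q$, with the smallest one omitted, is at least $q^{-C}$.

\subsection{Integrated Density of States and Spectral Gaps}
Let $N$ be the integrated density of states of $H_\theta$, also regarded as a measure.
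The Lyapunov exponent is $\gamma(z)=\int\log|z-E|\,dN(E)$.
The four parts of the next theorem are proved in \cite{AJ,JK}, \cite{BJ}, \cite{JM,DF}, and \cite{CS}, respectively.

\begin{thm}\label{thm:ids}
\begin{enumerate}[(i)]
\item $\Sigma\subset[-4,4]$ is a Cantor set of positive measure.
\item $\gamma$ is continuous and vanishes on $\Sigma$.
\item Each bounded gap has a unique label $k\in\Z\setminus\{0\}$ with $N\equiv k\alpha \bmod 1$ on the gap.
\item $N(I)\le C/\log(1/|I|)$ for intervals $I$ with $|I|\le1/2$.
\end{enumerate}
\end{thm}

\noindent
Thus $\Omega=\overline\CC\setminus\Sigma$ is regular, $\gamma$ is its Green function with pole at $\infty$, and $N$ is harmonic measure.
Let $G_k$ be the gap with label $k$; labels with no open gap are ignored.
The function $\gamma$ has one critical point $c_k$ in each $G_k$ and no others.
The \textit{height} of $G_k$ is $\gamma_k=\gamma(c_k)=\max_{G_k}\gamma$.
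By the Combes--Thomas estimate, $\gamma(z)\ge c|\Im z|$ for $|z|\le10$. The same bound holds for periodic Schrödinger operators.

\subsection{The Dual Operator and Periodic Approximants}
For $x\in\CC$ define
\[
(\widehat H_x\psi)_n=\lambda(\psi_{n+1}+\psi_{n-1})+2\cos(2\pi(x+n\alpha))\psi_n,\qquad
M(x,z)=\begin{pmatrix}z-2\cos2\pi x&-\lambda\\ \lambda&0\end{pmatrix}.
\]
By Aubry duality, for real $x$ this family has spectrum $\Sigma$ and density of states $N$.
Its transfer matrix is $\lambda^{-1}M$.
For an integer interval $I$, let $M_I$ be the ordered product of $M(x+n\alpha,z)$ over $n\in I$.
Its upper left entry is $P_I=\det(z-\widehat H_x|_I)$, with $P_\varnothing=1$.
Solutions of $\widehat H_x\psi=z\psi$ satisfy
\begin{equation}\label{eq:poisson}
P_{(m,n)}\psi_i=\lambda^{i-m}P_{(i,n)}\psi_m+\lambda^{n-i}P_{(m,i)}\psi_n\qquad(m<i<n).
\end{equation}

\begin{lem}\label{lem:bdd}
For every $z\in\CC$ there are $\zeta$ with $2\pi\Im\zeta=\gamma(z)$ and a solution of $\widehat H_\zeta\psi=z\psi$ with $\psi_0=\|\psi\|_\infty=1$.
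\end{lem}
\begin{proof}
Let $L(y)$ be the Lyapunov exponent of $M(\cdot+iy,z)$.
By \cite{Av}, $L$ is convex and piecewise affine with slopes in $2\pi\Z$, and it is affine near any $y$ where $\lambda^{-1}M(\cdot+iy,z)$ is uniformly hyperbolic.
The Thouless formula gives $L(0)=\gamma(z)$, and $L(y)=2\pi|y|+o(1)$ at infinity.
Hence $L(y)=\max\{\gamma(z),2\pi|y|\}$.
At $2\pi y=\gamma(z)$ the cocycle is therefore not uniformly hyperbolic, so it has a nonzero bounded orbit.
Translation and compactness give the normalization.
\end{proof}

We call such a $\zeta$ a \textit{phase of} $z$.
A superscript $0$ means that $\alpha$ is replaced by $p/q$.
If $|\Im x|$ and $\dist(z,\Sigma)$ are $o(1)$ and $I\subset[-10q,10q]$, then
\begin{equation}\label{eq:upper}
\|M_I\|,\ \|M_I^0\|\lesssim1,\qquad \|M_I-M^0_I\|\lesssim h .
\end{equation}
Indeed, $M$ has exponent zero for $z\in\Sigma$.
Given $\epsilon>0$, unique ergodicity \cite{Fu} and compactness yield $\|M_I\|\le C_\epsilon e^{\epsilon|I|}$ whenever $\Im x$, $\dist(z,\Sigma)$, and the change of frequency are small enough.
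Telescoping gives the second bound.
Cauchy estimates extend the first bound to derivatives in $x,z$ of any fixed order.

Chambers' formula (see \cite{AMS}) provides a monic real polynomial $\Delta$ of degree $q$ with
\[
\tr M^0_{[0,q)}(x,z)=\Delta(z)-2\cos2\pi qx,
\]
such that $H_\theta^0$ has discriminant $\Delta(z)-2\lambda^q\cos2\pi q\theta$.
The set $\Sigma_0=\Delta^{-1}[-2,2]$ is symmetric about $0$ and consists of $q$ disjoint bands.
It lies within $o(1)$ of $\Sigma$ \cite{AMS}, and its Green function $\gamma_0$ tends to $\gamma$ locally uniformly off $\Sigma$.
By \eqref{eq:upper}, $|\Delta'|\lesssim1$ on $\Sigma_0$, so every band has length $\gtrsim1$.

\begin{lem}\label{lem:per}
Assume $h\le e^{-cq}$. Let $\dist(z,\Sigma)=o(1)$, let $\zeta$ be a phase of $z$, and put $\tau=\Delta(z)-2\cos2\pi q\zeta$.
\begin{enumerate}[(i)]
\item $|\tau|\lesssim\lambda^q+h$.
\item $d=\min\{1,\dist(\lambda^{-q}\tau,[-2,2])\}$ satisfies $d^3\lesssim h\lambda^{-q}$.
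\item $|\Delta'|+|\Delta''|\gtrsim1$ on $\Sigma\cup\Sigma_0$.
\item If $E\in\Sigma_0$ and $\delta\le e^{-cq}$, the component of $\{|\Delta-\Delta(E)|<\delta^2\}$ containing $E$ has diameter $\lesssim\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
The matrix $M_{[jq,(j+1)q)}$ is within $e^{o(q)}(1+|j|)h$ of $M^0_{[0,q)}$.
A $2\times2$ matrix plus its adjugate is its trace times the identity. Hence the solution in Lemma~\ref{lem:bdd} satisfies
\[
|\lambda^q(\psi_{(j+1)q}+\psi_{(j-1)q})-\tau\psi_{jq}|\lesssim(1+|j|)h\qquad(j\in\Z).
\]
The case $j=0$ gives (i).
The free resolvent kernel at $\lambda^{-q}\tau$ is bounded by $Cd^{-1}e^{-cd|j|}$. Applying it gives $1=\psi_0\lesssim d^{-3}h\lambda^{-q}$, which is (ii).

For $E\in\Sigma\cup\Sigma_0$, the number $\Delta(E)$ is exponentially close to $[-2,2]$ by (i).
The Combes--Thomas bound for $\gamma_0$ gives $\dist(\Delta(E+i\eta),[-2,2])\ge c\eta^2$.
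Taylor's formula with a sufficiently small $\eta\gtrsim1$ proves (iii).
By (iii), for exponentially small $\rho$ we have $|\Delta'(E)+\frac12\Delta''(E)(z-E)|\gtrsim\rho$ on one of the circles $|z-E|=\rho$, $|z-E|=3\rho$.
On that circle $|\Delta(z)-\Delta(E)|\gtrsim\rho^2$, which proves (iv).
\end{proof}

\subsection{Widom Domains and The Direct Cauchy Theorem}\label{sub:widom}
The \textit{Parreau--Widom condition} is $\sum_k\gamma_k<\infty$. Assume it in this subsection.
Let $g(z,z')$ be the Green function of $\Omega$, and let $\mathfrak z:\mathbb D\to\Omega$ be a universal covering with $\mathfrak z(0)=\infty$.
For a character $\chi$ of the covering group, $L^p(\chi)$ and $H^p(\chi)$ consist of the elements of $L^p(\partial\mathbb D)$ and $H^p(\mathbb D)$ that are automorphic with character $\chi$.
There are character automorphic Blaschke products $\mathfrak b,\Psi$ with
\[
-\log|\mathfrak b|=\gamma\circ\mathfrak z,\qquad -\log|\Psi|=\textstyle\sum_k g(\mathfrak z,c_k),\qquad (\mathfrak b\mathfrak z)(0)>0 .
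\]
Denote their characters by $\chi_{\mathfrak b},\chi_\Psi$.
One says that \textit{DCT holds} if, for every $f\in H^1(\chi_\Psi)$, the mean of $f/\Psi$ over $\partial\mathbb D$ is $(f/\Psi)(0)$.
Let $K^\chi$ be the normalized reproducing kernel of $H^2(\chi)$ at $0$.
The next theorem is from \cite{SY}; see \cite[sections 1--2]{VoY} for this formulation.

\begin{thm}[Functional Model]\label{thm:SY}
Assume the Parreau--Widom condition and DCT.
The functions $\mathfrak b^nK^{\chi\chi_{\mathfrak b}^{-n}}$, $n\in\Z$, form an orthonormal basis of $L^2(\chi)$, and those with $n\ge m$ span $\mathfrak b^mH^2(\chi\chi_{\mathfrak b}^{-m})$.
In this basis multiplication by $\mathfrak z$ is a Jacobi matrix $J[\chi]$.
The map $\chi\mapsto J[\chi]$ is norm continuous on the compact group of characters.
Its range is the set of reflectionless Jacobi matrices with spectrum $\Sigma$.
\end{thm}

\noindent
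By Theorem~\ref{thm:ids} and Kotani theory \cite{DF}, $H_\theta$ lies in this range for almost every $\theta$. Since the range is closed, it does so for every $\theta$.

\section{Proof of Main Theorem}\label{sec:main}

\begin{lem}\label{lem:tail}
If $\lambda<e^{-\beta(\alpha)}$, there is $c_0\in(0,1)$ such that $\sum_{|k|\ge q/2}\gamma_k\le e^{-c_0q}$ for all large $q$.
\end{lem}

\begin{lem}\label{lem:neg}
Assume $e^{-\beta(\alpha)}<\lambda<1$. Then $\sum_k\gamma_k=\infty$.
Moreover, let $E_*$ lie in a bounded gap, and let $\Pi_\theta(t)$ be the spectral projection of $J_\theta(t)$ onto $(-\infty,E_*)$. Then
\begin{equation}\label{eq:unb}
\sup_{\theta,t,n}\Big|\sum_{j=1}^n\big(\Pi_\theta(t)-\Pi_\theta(0)\big)_{jj}\Big|=\infty .
\end{equation}
\end{lem}

\noindent
These two lemmas are proved in sections~\ref{sec:tail} and~\ref{sec:neg}.
The next one is our version of the argument in \cite{Ta}.

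\begin{lem}\label{lem:dct}
If $\lambda<e^{-\beta(\alpha)}$, then DCT holds in $\Omega$.
\end{lem}
\begin{proof}
Call a label \textit{small} if $|k|<q/2$, and put $\kappa=c_0/10$.
There are fewer than $q$ small labels.
By pigeonholing and Lemma~\ref{lem:tail}, there is a level $\eta\in[e^{-c_0q/2},e^{-c_0q/4}]$ with $|\log(\gamma_k/\eta)|\ge\kappa$ for every $k$.
We claim that
\begin{equation}\label{eq:level}
\textstyle\sum_k g(z,c_k)\le C\qquad\text{whenever }\gamma(z)=\eta .
\end{equation}

The region $|\log(\gamma/\eta)|<\kappa$ contains no critical point, so in the metric $|\nabla\gamma||dz|$ it is a union of flat cylinders.
The circumference of a cylinder is $2\pi$ times the $N$-measure it encloses.
It crosses $\R$ only in unbounded gaps and in gaps with small labels, so its circumference is at least $\pi/q$ by \eqref{eq:sep}.
Thus the flat disc of radius $\kappa\eta/2$ about $z$ is embedded.
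In this metric the integral of $g(\cdot,c_k)$ over $\{\gamma=s\}$ is $2\pi\min\{s,\gamma_k\}$.
The mean value property on the disc now gives
\begin{equation}\label{eq:gk}
g(z,c_k)\le C\min\{1,\gamma_k/\eta\}.
\end{equation}
By Lemma~\ref{lem:tail}, the labels that are not small contribute $o(1)$ to \eqref{eq:level}.

Put $x=\Re z$ and $r=\sqrt\eta$. Note that $|\Im z|\le C\eta<r$.
By Theorem~\ref{thm:ids}(iv), $N([x-2r,x+2r])\le C/q$.
The values of $N$ on gaps with small labels are $1/(2q)$-separated.
So at most $C$ small labels have $|c_k-x|\le2r$, and by \eqref{eq:gk} they contribute at most $C$.

For any other small label, $g(\cdot,c_k)\le Cq$ on the disc $|\xi-x|\le r$.
Indeed, $g(\xi,c_k)+\log|\xi-c_k|-\gamma(\xi)$ is harmonic in $\Omega$ and at most $\log8$ on $\Sigma$.
The function $\Re\big((\xi-x)^2\big)/r^2+C\gamma(\xi)/r$ is harmonic off $\Sigma$ and nonnegative on $\Sigma$.
For large $C$ it is at least $1$ on $|\xi-x|=r$, because $\gamma(\xi)\ge c|\Im\xi|$.
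Comparing the two functions at $\xi=z$ gives $g(z,c_k)\le Cq\eta/r$.
These labels contribute $o(1)$ in total, and \eqref{eq:level} follows.

Let $f\in H^1(\chi_\Psi)$.
The quotient $f/\Psi$ descends to a meromorphic function on $\Omega$ whose product with $\partial_z\gamma$ is holomorphic.
By Cauchy's theorem, $(f/\Psi)(0)$ is its mean over $\{\gamma=\eta\}$ with respect to harmonic measure at $\infty$.
Equivalently, let $X$ be Brownian motion in $\mathbb D$ started at $0$, and let $T_\eta$ be the first time that $\gamma(\mathfrak z(X))=\eta$.
Then $(f/\Psi)(X_{T_\eta})$ has expectation $(f/\Psi)(0)$.
As $q\to\infty$, the times $T_\eta$ tend to the exit time from $\mathbb D$.
The variables $f(X_{T_\eta})$ are uniformly integrable since $f\in H^1$, and $|\Psi(X_{T_\eta})|\ge e^{-C}$ by \eqref{eq:level}.
Both $f$ and $\Psi$ converge almost surely along $X$ to their boundary values.
Passing to the limit gives DCT.
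\end{proof}

\noindent
Lemmas~\ref{lem:tail}--\ref{lem:dct} contain Theorem~\ref{thm:widom}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Theorem~\ref{thm:SY} applies, so $H_\theta=J[\chi]$ for some $\chi$.
Let $\Phi$ be holomorphic in $\mathbb D$, with $\Phi(0)$ real and $\Re\Phi$ the Poisson integral of $\mathfrak z|_{\partial\mathbb D}$.
The functions $e^{-t\Phi}$ are bounded and character automorphic.
Their characters $\chi_t$ form a continuous one-parameter group.
Let $R_t$ be the matrix of multiplication by $e^{-t\Phi}$ from $L^2(\chi)$ to $L^2(\chi\chi_t)$.
Then $R_t^{\pm1}$ are lower triangular with positive diagonal, and
\[
R_t^*R_t=e^{-2tH_\theta},\qquad J[\chi\chi_t]=R_tH_\theta R_t^{-1}.
\]
The matrix $J-B$ is lower triangular. Solve $\dot S=-(J-B)S$, $S_0=1$, along $J=J_\theta(t)$.
The Lax equation gives $J_\theta(t)=S_tH_\theta S_t^{-1}$.
Hence $\frac d{dt}S^*S=-2S^*SH_\theta$ and $S_t^*S_t=e^{-2tH_\theta}$.
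So $R_tS_t^{-1}$ is unitary, and both it and its inverse are lower triangular with positive diagonal.
It is therefore the identity.
Thus $J_\theta(t)=J[\chi\chi_t]$, which is almost periodic in norm.

(ii) Fix $E_*$ in a bounded gap.
Let $u\neq0$ solve $J_\theta(t)u=E_*u$ and be real and square summable at $+\infty$.
With $\mathcal G=(J_\theta(t)-E_*)^{-1}$, the line through $(u_0,a_{-1}u_{-1})$ is the range of
\[
\begin{pmatrix}\mathcal G_{00}&a_{-1}\mathcal G_{0,-1}\\ a_{-1}\mathcal G_{0,-1}-1&a_{-1}^2\mathcal G_{-1,-1}\end{pmatrix}.
\]
This singular matrix never vanishes, since its off-diagonal entries differ by $1$.
So the line extends continuously to the closure of the orbit in the topology of coordinatewise convergence.
Let $\pi\varphi_\theta(t)$ be the angle through which the line turns between times $0$ and $t$.

Up to a bounded error, $\sum_{j=1}^n\Pi_\theta(t)_{jj}$ counts the eigenvalues of $J_\theta(t)|_{[1,n]}$ below $E_*$.
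To see this, write $\Pi$ as a smooth function of $J$, and note that a restriction has at most four eigenvalues in a gap.
Sturm oscillation theory expresses this count through the Prüfer angles of $u$ at $0$ and $n$.
Consequently, uniformly in $\theta,t,n$,
\begin{equation}\label{eq:sturm}
\Big|\sum_{j=1}^n\big(\Pi_\theta(t)-\Pi_\theta(0)\big)_{jj}\Big|=|\varphi_{\theta+n\alpha}(t)-\varphi_\theta(t)|+O(1).
\end{equation}

Let $Y_m$ be the closed set of $\theta$ for which $\sup_t|\varphi_\theta(t)-\omega(\theta)t|\le m$ for some real $\omega(\theta)$.
If all coordinates of $J_\theta(t)$ are almost periodic, then so is the line.
Bohr's theorem on the argument then puts $\theta$ in some $Y_m$.
Suppose that some $Y_m$ contains an interval.
By \eqref{eq:sturm} with $n=1$ and minimality, $Y_{m'}=\TT$ for some $m'$.
Then $\omega$ is continuous, being the uniform limit of $\varphi_\theta(t)/t$. It is also invariant under $\theta\mapsto\theta+\alpha$, hence constant.
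So \eqref{eq:sturm} is bounded, contrary to Lemma~\ref{lem:neg}.
Hence $\bigcup_mY_m$ is meager, which proves the second assertion.

Finally, $\|J_\theta(t)-J_\theta(t')\|$ is continuous and invariant in $\theta$, hence independent of $\theta$.
Almost periodicity in norm for one phase would imply it for all phases, which we have just excluded.
\end{proof}

\section{Proof of Lemma~\ref{lem:tail}}\label{sec:tail}
\noindent
The first two lemmas need no arithmetic assumption.

\begin{lem}\label{lem:length}
If $|k|\ge q/2$, then $|G_k|\le e^{-cq}$.
\end{lem}
\begin{proof}
Put $m=\lfloor q/100\rfloor$, $n=\lfloor q/10\rfloor$, and $d=\lambda^{m/8}$.
Suppose $E\in G_k$ has $\dist(E,\Sigma)=d$. It suffices to show that $|k|\le2n$.
Let $S_j(x)=\lambda^{-j}M_{[0,j)}(x,E)$, and use Hilbert--Schmidt norms.

The function $\log\|M_{[0,m)}\|$ has nonnegative mean and is at most $o(q)$.
So the set $\{x\in\TT:\|S_m(x)\|\le\lambda^{-m/2}\}$ has measure $o(1)$.
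It has at most $4m$ components, because $\|S_m\|^2$ is a trigonometric polynomial of degree $2m$.
By \eqref{eq:sep}, it contains at most $4m+o(q)$ of the points $x+j\alpha$, $0\le j\le n-m$, so it misses one of them.
Since $S_m(x+j\alpha)=S_{j+m}(x)S_j(x)^{-1}$, the matrix $Q=\sum_{j=0}^nS_j^TS_j$ satisfies $\tr Q(x)\ge\lambda^{-m/2}$ for every $x$.

Let $s(x)$ be a unit vector in the stable direction.
Applying $(\widehat H_x-E)^{-1}$ to the truncated decaying solution gives $\langle Qs,s\rangle\le Cd^{-2}=o(\tr Q)$.
Hence the eigenvalues of $Q(x)$ are distinct, and the line of $s(x)$ is uniformly close to the lower eigenline.
The two lines have the same degree as maps $\TT\to\R\mathbb P^1$.
For the stable line the degree is $\pm k$, by gap labeling.
For the eigenline it is the winding number of $Q_{11}-Q_{22}+2iQ_{12}$, a trigonometric polynomial of degree at most $2n$.
\end{proof}

\begin{lem}\label{lem:holder}
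If $E\in\R$ and $d=\dist(E,\Sigma)=o(1)$, then $\gamma(E)^2\lesssim d+\lambda^{q/5}$.
\end{lem}
\begin{proof}
Assume $d>0$. Let $\zeta$ be a phase of $E$, so that $\widehat H_{\bar\zeta}\bar\psi=E\bar\psi$ as well.
Let $\zeta_0\in\R$ be a phase of a nearest point of $\Sigma$.
Put $m=\lfloor7q/5\rfloor$ and $P(x)=P_{[0,m)}(x,E)$.
By \eqref{eq:poisson} with $i=0$ and by \eqref{eq:upper}, we have $|P|\lesssim d+\lambda^{q/5}$ at the $3q$ points
\[
\xi-j\alpha,\qquad \xi\in\{\zeta,\bar\zeta,\zeta_0\},\quad \lfloor q/5\rfloor\le j<\lfloor q/5\rfloor+q .
\]
In the variable $w=e^{2\pi ix}$ these nodes $w_i$ lie on three circles, of radii $1$ and $e^{\pm\gamma(E)}=1+o(1)$.
The sine product bound stated after \eqref{eq:sep}, applied on each circle, gives $\prod_{l\ne i}|w_i-w_l|\gtrsim\gamma(E)^2$.
The polynomial $\widetilde P=w^{3q-1-m}P$ has degree $3q-1$ and a leading coefficient of modulus one.
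Lagrange interpolation gives
\[
1\le\sum_i\frac{|\widetilde P(w_i)|}{\prod_{l\ne i}|w_i-w_l|}\lesssim\frac{d+\lambda^{q/5}}{\gamma(E)^2}.\qedhere
\]
\end{proof}

\noindent
These lemmas provide $c_1>0$ such that
\begin{equation}\label{eq:crude}
\gamma_k\le e^{-2c_1q}\qquad(|k|\ge q/2).
\end{equation}
This is not enough when $q'$ is exponentially large.
In the next two lemmas we assume $h\le e^{-c_1q}$ and put $\varkappa=\lambda^q+h^2$.
We first correct Chambers' formula so that the error $h$ in Lemma~\ref{lem:per}(i) becomes $h^2$.

\begin{lem}\label{lem:disc}
There is $r$ with $1\lesssim r\le q^{-2}$ and the following property.
For all $x_0\in\R$ and $E_0\in\Sigma$ there is a function $\mathcal E$, holomorphic on $\{|x-x_0|,|z-E_0|<4r\}$ and real for real arguments, with $|\mathcal E|\lesssim\sqrt\varkappa$.
If $|\zeta-x_0|,|z-E_0|<r$, $\widehat H_\zeta\psi=z\psi$, and $|\psi_i|=\|\psi\|_\infty=1$ for some $|i|\le q$, then
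\begin{equation}\label{eq:disc}
|\Delta(z)-2\cos2\pi q\zeta'+\mathcal E(\zeta',z)|\lesssim\varkappa\qquad\text{for some }\zeta'\in\zeta+[-4h,4h].
\end{equation}
\end{lem}
\begin{proof}
Differentiating the trace in $z$ gives
\[
\Delta'=\sum_{0\le m<q}P^0_{(m,m+q)},\qquad \Delta''=2\sum_{0\le m<n<q}P^0_{(m,n)}P^0_{(n,m+q)} .
\]
By Lemma~\ref{lem:per}(iii), one of these terms has modulus $\gtrsim1$ at $(x_0,E_0)$.
Mark the sites $m+q\Z$ if the term is in the first sum, and the sites $\{m,n\}+q\Z$ if it is in the second.
In the second case relabel so that $0\le m<q$ and $m<n\le m+q/2$.
Let $i^\pm$ be the marked neighbors of a marked site $i$.
By \eqref{eq:upper}, for a suitable $r\gtrsim1$ we have $1\lesssim|P_{(i,i^+)}|\lesssim1$ on the bidisc, for all marked $|i|\le8q$.
Formula \eqref{eq:poisson} becomes
\begin{equation}\label{eq:chain}
A_i\psi_i=s_{i^-}\psi_{i^-}+s_i\psi_{i^+},\qquad
A_i=\frac{P_{(i^-,i^+)}}{P_{(i^-,i)}P_{(i,i^+)}},\quad s_i=\frac{\lambda^{i^+-i}}{P_{(i,i^+)}} .
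\end{equation}
It also shows that $|\psi_i|\gtrsim1$ at some marked site with $|i|\le2q$.
Translate $\psi$ by a multiple of $q$ so that this site is $m$ or $n$. This replaces $\zeta$ by some $\zeta'\in\zeta+[-4h,4h]$.

In the first case put $\mathcal D=P_{(m,m+q)}A_m$. By \eqref{eq:chain}, $|\mathcal D(\zeta',z)|\lesssim\lambda^q$.

In the second case put $\mathcal D=P_{(m,n)}P_{(n,m+q)}(A_mA_n-s_m^2)$. By \eqref{eq:chain},
\begin{align*}
(A_mA_n-s_m^2)\psi_m&=s_{n-q}A_n\psi_{n-q}+s_ms_n\psi_{m+q},\\
(A_mA_n-s_m^2)\psi_n&=s_nA_m\psi_{m+q}+s_ms_{n-q}\psi_{n-q}.
\end{align*}
Since $|A_{i+q}-A_i|\lesssim h$, equation \eqref{eq:chain} at $n-q$ and at $m+q$ gives $|A_n\psi_{n-q}|+|A_m\psi_{m+q}|\lesssim\lambda^{n-m}+h$.
Hence $|\mathcal D(\zeta',z)|\lesssim\lambda^q+\lambda^{q/2}h\lesssim\varkappa$.

Finally, take the Schur complement of the periodic Floquet matrix onto the marked sites.
It shows that $\Delta(z)-2\cos2\pi qx$ equals $\mathcal D^0$ in the first case and $\mathcal D^0-P^0_{(m,n)}P^0_{(n,m+q)}(s_n^0)^2$ in the second.
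Thus $\mathcal E=\mathcal D-\Delta+2\cos2\pi qx$ satisfies $|\mathcal E|\lesssim h+\lambda^q\lesssim\sqrt\varkappa$.
\end{proof}

\begin{lem}\label{lem:strong}
Let $\mathcal K=\{k:q/2\le|k|<q'/2\}$. Then $\sum_{k\in\mathcal K}\gamma_k\lesssim\varkappa/h+e^{-2c_1q}$.
\end{lem}
\begin{proof}
By \eqref{eq:sep}, an interval $I$ contains at most $1+N(I)/h$ points $c_k$ with $k\in\mathcal K$.
Choose $\rho$ with $1\lesssim\rho<r/4$ so small that, for every $E_0\in\Sigma$, two conditions hold.
First, $|\Delta(z)-\Delta(E_0)|\le r^3$ for $|z-E_0|\le4\rho$.
Second, one of $|\Delta'|,|\Delta''|$ is $\gtrsim1$ throughout $W=[E_0-\rho,E_0+\rho]$.
By Lemma~\ref{lem:length}, the points $c_k$, $k\in\mathcal K$, are covered by $\lesssim1$ such windows. So we fix one window $W$.

We use the following consequence of \eqref{eq:disc} for real $z=E$ and $2\pi\Im\zeta'=\gamma(E)$.
Put $\xi=2\pi q\zeta'$. Since $\mathcal E$ is real for real arguments, taking imaginary parts gives $\gamma(E)|\sin\Re\xi|\lesssim\varkappa+\sqrt\varkappa\,\gamma(E)$.
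Thus, for a sufficiently large $\varkappa_1=e^{o(q)}\varkappa$,
\begin{equation}\label{eq:im}
|\sin\Re\xi|\ge\sqrt{\varkappa_1}\quad\Longrightarrow\quad\gamma(E)\lesssim\varkappa/|\sin\Re\xi| .
\end{equation}

Suppose first that $|\Delta(E_0)|<2-2r^3$.
For a phase $\zeta$ of $c_k\in W$, Lemma~\ref{lem:per}(i) gives $|\sin(2\pi q\Re\zeta)|\gtrsim1$.
Lemma~\ref{lem:disc} with $x_0=\Re\zeta$ applies by \eqref{eq:crude}, and \eqref{eq:im} gives $\gamma_k\lesssim\varkappa$.
The window contributes $\lesssim\varkappa/h$.

Otherwise $\Delta(E_0)$ is within $2r^3$ of $\pm2$.
We treat $+2$ and take $x_0=0$. For $-2$, take $x_0=1/(2q)$ and reverse the signs.
If $|z-E_0|\le4\rho$, Lemma~\ref{lem:per}(i) places any phase of $z$ within $Cr^{3/2}$ of $q^{-1}\Z$.
After translating $\psi$ by fewer than $q$ sites, Lemma~\ref{lem:disc} applies.
Put $R(z)=\Delta(z)-2+\mathcal E(0,z)$.
We have $|\mathcal E(\zeta',z)-\mathcal E(0,z)|\lesssim\sqrt\varkappa|\xi|$ and $\xi=o(1)$.
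So after enlarging $\varkappa_1$,
\[
|R(z)+\xi^2|\le\tfrac1{10}|\xi|^2+\varkappa_1,\qquad \Im\xi=q\gamma(z).
\]
This has three consequences.
\begin{enumerate}[(a)]
\item $\gamma(z)\lesssim(|R(z)|+\varkappa)^{1/2}$ for $|z-E_0|\le4\rho$.
\item $R\le\varkappa_1$ on $\Sigma\cap W$, because $\xi$ is real there.
\item If $E\in W$ and $R(E)\le\varkappa_1$, then $\gamma(E)\lesssim\varkappa(|R(E)|+\varkappa)^{-1/2}$.
\end{enumerate}
For (c), use (a) when $|R|\le10\varkappa_1$. When $R<-10\varkappa_1$ we have $\Re(\xi^2)\ge\frac34|R|$, and \eqref{eq:im} applies.

One of $|R'|,|R''|$ is $\gtrsim1$ throughout $W$.
So $\{R>\varkappa_1\}\cap W$ consists of at most two intervals.
By (b) it meets at most two gaps, which contribute at most $2e^{-2c_1q}$ by \eqref{eq:crude}.

For $\sqrt\varkappa\le\delta\le1$, the set $\{|R|\le\delta^2\}\cap W$ consists of at most two intervals $I$, each of length $\lesssim\delta$.
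The quadratic Taylor polynomial of $R$ at the midpoint of $I$ is $\lesssim\delta^2$ on $I$.
Hence $|R|\lesssim\delta^2$ on the concentric disc of radius $|I|$, and $\gamma\lesssim\delta$ there by (a).
Jensen's formula gives $N(I)\lesssim\delta$.
Since $\delta\ge h$, the interval $I$ contains $\lesssim\delta/h$ of our points $c_k$.
By (c), each of the $O(q)$ dyadic values of $\delta$ contributes $\lesssim(\delta/h)(\varkappa/\delta)=\varkappa/h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
If $h>e^{-c_1q}$, then \eqref{eq:crude} gives $\sum_{\mathcal K}\gamma_k\le q'e^{-2c_1q}\le e^{-c_1q}$.
Otherwise Lemma~\ref{lem:strong} gives $\sum_{\mathcal K}\gamma_k\lesssim\lambda^q/h+e^{-c_1q}$, and $\lambda^q/h\lesssim(\lambda e^{\beta(\alpha)})^q$.
In both cases the sum is at most $e^{-cq}$.
Add these bounds over $q$ and all later denominators.
\end{proof}

\section{Proof of Lemma~\ref{lem:neg}}\label{sec:neg}
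\noindent
For $z\notin\Sigma$ put $F=\log|J_\theta(t)-z|$ and $\varrho_n=F_{nn}-\log a_{n-1}$.
The Lax equation gives $\dot F_{nn}=2a_nF_{n,n+1}-2a_{n-1}F_{n-1,n}$.
Hence there is a unique function $U=U_\theta(n,t;z)$ with $U(0,0)=0$ and
\[
U(n,t)-U(n-1,t)=\varrho_n,\qquad \partial_tU(n,t)=2a_nF_{n,n+1}+\Re z-b_n .
\]
It is harmonic in $z\in\CC\setminus\Sigma$, and $U-n\log|z|-t\Re z$ is bounded near $\infty$.
The mean $\EE\varrho_n$ is conserved, so it equals $\gamma(z)$.
We will follow the Fourier coefficient
\[
f(t,z)=\EE\big[e^{-2\pi iq\theta}\varrho_0\big],
\]
which is harmonic in $\Omega$.
By covariance, $U_\theta(n,t)-U_{\theta-\alpha}(n,t)=\varrho_n(t)-\varrho_0(0)$. Therefore
\begin{equation}\label{eq:four}
|e^{2\pi inq\alpha}f(t,z)-f(0,z)|\le2\pi h\,\EE|U(n,t;z)| .
\end{equation}
Summing a geometric series shows that, for any $v\in L^1(\TT)$ and $n=\lfloor1/(2h)\rfloor$,
\begin{equation}\label{eq:birk}
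\textstyle|\EE[e^{-2\pi iq\theta}v(\theta)]|\le Ch\,\EE\big|\sum_{j=1}^nv(\theta+j\alpha)\big| .
\end{equation}
Let $T(n,t;z)$ be the matrix that carries $(u_0,a_{-1}u_{-1})$ at time $0$ to $(u_n,a_{n-1}u_{n-1})$ at time $t$, for joint solutions of $Ju=zu$ and $\dot u=Bu$.
It is entire in $z$ and has determinant one.
Put $\ell(z)=\log(20/|\Im z|)$.

\begin{lem}\label{lem:U}
For nonreal $z$ with $|z|\le10$, uniformly in $\theta,n,t$:
\begin{enumerate}[(i)]
\item $\log\|T(n,t;z)\|=|U(n,t;z)|+O(\ell)$;
\item $\EE|U(n,t;z)|\le C(|n|+|t|)\gamma(z)+C\ell$;
\item $|f(t,z)|\le C\gamma(z)+Ch\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
By symmetry let $\Im z>0$. Put $\mathcal G=(J-z)^{-1}$.
Let $u$ be the joint solution that is square summable at $+\infty$, with $u_0(0)=1$.
On $[n,\infty)$ we have $\partial_zu-\mathcal G(1_{>n}u)=\omega_nu$ for a scalar $\omega_n$, since the left side is a decaying solution there.
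Evaluation at $n$ gives
\[
\omega_n=\partial_z\log u_n-\sum_{j>n}\mathcal G_{nj}^2/\mathcal G_{nn},\qquad \omega_n-\omega_{n-1}=\mathcal G_{nn}.
\]
The operator $\partial_t-B$ commutes with $\mathcal G$, and $[B,1_{>n}]u=a_n(u_{n+1}\delta_n+u_n\delta_{n+1})$.
Applying $\partial_t-B$ and evaluating at $n+1$ gives $\dot\omega_n=2a_n\mathcal G_{n,n+1}-1$.
Since $2\partial_zF=-\mathcal G$, it follows that $2\partial_zU(n,t)=\omega_0(0)-\omega_n(t)$.

The sum over $j>n$ above has modulus at most $1/\Im z$, because $\sum_j|\mathcal G_{nj}|^2=\Im\mathcal G_{nn}/\Im z$. It is $O(|z|^{-3})$ at infinity.
The function $U+\log|u_n(t)|$ tends to $0$ as $\Im z\to\infty$, because $u_n/u_{n-1}\sim a_{n-1}/z$ and $\dot u_n/u_n=b_n-z+O(1/z)$.
Integration along a vertical ray gives
\begin{equation}\label{eq:Uu}
U(n,t;z)=-\log|u_n(t)|+O(\ell).
\end{equation}

Consider the vectors $(1,a_{n-1}u_{n-1}/u_n)$ formed from $u$ and from the solution that decays at $-\infty$.
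They have norm $O(1/\Im z)$, and their determinant has modulus $1/|\mathcal G_{nn}|\ge\Im z$.
In these bases at $(0,0)$ and $(n,t)$, the matrix $T$ is diagonal with first entry $u_n(t)$.
Together with $\det T=1$, this proves (i).

Put $Q_n=\sum_{j\ge n}|u_j|^2$. Then $\log Q_n=2\log|u_n|+O(\ell)$.
The stationary increments $\log(Q_n/Q_{n+1})$ are nonnegative, and by \eqref{eq:Uu} their mean is $2\gamma(z)$ at all times.
By the eigenvalue equation,
\[
|\dot Q_n|=2a_{n-1}|\Re(u_{n-1}\bar u_n)|\le C(|u_n|^2+|u_{n+1}|^2)\le CQ_n\log(Q_n/Q_{n+2}).
\]
So $\EE|\partial_t\log Q_n|\le C\gamma(z)$, and (ii) follows.
Likewise $\EE|\sum_{j=1}^n\varrho_j(t)|\le n\gamma(z)+C\ell$, and (iii) follows from \eqref{eq:birk}.
\end{proof}

From now on $\lambda>e^{-\beta(\alpha)}$. Put $\mu=\lambda^{q/2}$.
We choose $\sigma>0$ and a sequence of convergents along which $\varepsilon=e^{-\sigma q}$ satisfies
\[
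h\le\varepsilon^4\mu^2,\qquad \mu^{1/3}\le\varepsilon .
\]
Let $\nu_0$ be harmonic off $\Sigma_0$, zero on $\Sigma_0$, and equal to $\Re z+O(1)$ at infinity.
The maximum principle gives $|\nu_0|\le C_0\gamma_0$ for $|z|\le10$, with $C_0$ absolute.
An \textit{edge} is an endpoint of a band of $\Sigma_0$. Let $e_+$ be the largest edge.

\begin{lem}\label{lem:speed}
There are numbers $v_e\in[-C_0,C_0]$, one for each edge $e$, such that:
\begin{enumerate}[(i)]
\item $v_{e_+}\gtrsim1$, and $v_{e_+}-v_e\gtrsim1$ for $e\ne e_+$;
\item $|\nu_0-v_e\gamma_0|\lesssim\mu^{4/3}$ on the component of $\{|\Delta-\Delta(e)|<2\mu^{4/3}\}$ containing $e$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $2\partial_z\gamma_0=\Delta'/(q\sqrt{\Delta^2-4})$ and $2\partial_z\nu_0=Y/\sqrt{\Delta^2-4}$, with $Y$ a monic real polynomial of degree $q$.
Put $v=qY/\Delta'$ and $v_e=v(e)$.
For real $s$, Rolle's theorem for $\nu_0-s\gamma_0$ shows that $qY-s\Delta'$ vanishes in each of the $q-1$ bounded gaps. So all its zeros are real.
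Hence $v$ preserves the upper half-plane, and
\[
\textstyle v(z)=z+\mathrm{const}-\sum_jr_j/(z-x_j),\qquad r_j\ge0,
\]
with one point $x_j$ in each gap.
Thus $v'\ge1$ on the bands.
If $r_j>0$, then $v$ takes every real value in the $j$-th gap, which forces it to be larger at the right end of the gap than at the left end.
The same is clear if $r_j=0$.
So $v$ increases on $\Sigma_0$.
Since $v$ is odd and the last band has length $\gtrsim1$, we obtain (i).

A disc of radius $r\gtrsim1$ about $e$ meets only one gap of $\Sigma_0$, possibly unbounded.
On its upper half write $\gamma_0=\Re\Gamma$ and $\nu_0=\Re\Theta$, with $\Gamma,\Theta$ holomorphic and real on that gap.
Both are imaginary on the adjacent bands.
So $V=\Theta/\Gamma$ extends by reflection to the whole disc, and $V(e)=v_e$.
On the real diameter $|V|\le C_0$, by $|\nu_0|\le C_0\gamma_0$ and, on the bands, the Cauchy--Riemann equations.
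Off the diameter, $2C_0\pm V$ is a quotient of two numbers with positive real part.
Thus $V$ omits the real rays $|x|\ge2C_0$.
The Schwarz lemma gives $|V(z)-v_e|\le C|z-e|/r$ for $|z-e|\le r/2$.

On the component in (ii), $|z-e|\lesssim\mu^{2/3}$ by Lemma~\ref{lem:per}(iv), and $|\Gamma|\le C\mu^{2/3}$ because $\Delta=\Delta(e)\cosh q\Gamma$.
Now use $|\nu_0-v_e\gamma_0|\le|\Gamma||V-v_e|$.
\end{proof}

Write $\Delta(z)=(2+3\mu^2)\cos w$ with $\Im w\ge0$, and define
\[
\delta(z)=\min\{1,\dist(w,\pi\Z)\},\qquad \eta=\mu^{10},\qquad D=\{z:\Im w>\eta\}\cup\{\infty\}.
\]
By Lemma~\ref{lem:per}(iv), the complement of $D$ lies within $o(1)$ of $\Sigma$.
For $z$ within $o(1)$ of $\Sigma$, Lemma~\ref{lem:per}(ii) says that $\Delta(z)-2\cos2\pi q\zeta$ is within $\varepsilon\mu^2$ of $[-2\mu^2,2\mu^2]$.
In particular $\Im w=0$ on $\Sigma$, and so $\dist(\overline D,\Sigma)\ge e^{-Cq}$.
It also follows that
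\begin{equation}\label{eq:gam}
\gamma+\gamma_0\le\begin{cases}C\mu&\text{if }\delta\le10\mu,\\ C\varepsilon\mu^2/\delta&\text{if }\delta>10\mu,\end{cases}\qquad\text{outside }D.
\end{equation}
Indeed, in the first case $\cos2\pi q\zeta=\pm1+O(\mu^2)$.
In the second, $|\sin(2\pi q\Re\zeta)|\ge c\delta$ and $|\Im\cos2\pi q\zeta|\le C\varepsilon\mu^2$.
The argument for $\gamma_0$ is the same.
We call $\{z\in\partial D:\delta\le10\mu\}$ the \textit{core}.

We use two elementary observations.
First, a subharmonic function bounded by $A+C\ell$ on a disc of radius $e^{-Cq}$ is at most $A+Cq$ at its center. We refer to this as \textit{averaging}.
Applied to Lemma~\ref{lem:U}, with the harmonic term $\gamma$ moved to the left, it gives
\begin{equation}\label{eq:bdry}
\EE|U(n,t;z)|\lesssim(|n|+|t|)\gamma(z)+1,\qquad |f(t,z)|\lesssim\gamma(z)+h\qquad(z\in\partial D).
\end{equation}
Second, a boundary majorant that depends only on $\delta$ extends to $D$ by the Poisson integral in the half-plane $\Im w>\eta$.
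The extension of $\mu^2/(\delta+\mu)$ is $\lesssim\mu^2/(\delta+\mu)$.
If the majorant has integral $m$ over a period in $\Re w$, its extension is at most $Cm(1+1/(\Im w-\eta))$.

Let $\mathcal B_e$ be the component of $\{|\Delta-\Delta(e)|<\mu^{4/3}\}$ containing the edge $e$. These sets cover the core.
The next lemma is the transport law.

\begin{lem}\label{lem:transport}
Let $t\in\R$ and $s=2\pi(q\alpha-p)t$. At core points $z\in\mathcal B_e$,
\[
|f(t,z)-e^{iv_es}f(0,z)|\lesssim|s|\mu^{4/3}+h .
\]
\end{lem}
\begin{proof}
Take $n=-\lfloor v_et\rfloor$.
The function $\EE|U-n\gamma_0-t\nu_0|$ is bounded and subharmonic in $D$.
By \eqref{eq:gam}, \eqref{eq:bdry}, and the second observation,
\[
\EE|U(n,t;z)-n\gamma_0-t\nu_0|\lesssim\frac{|t|\mu^2}{\delta+\mu}+1\qquad(z\in D).
\]
Within distance $e^{-Cq}$ of $\partial\mathcal B_e$, the quantity $\delta$ is comparable to $\mu^{2/3}$.
There we obtain
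\[
\EE|U(n,t;z)|\le A+C\ell,\qquad A=e^{o(q)}(|t|\mu^{4/3}+1).
\]
For $z\in D$ this uses Lemma~\ref{lem:speed}(ii). For $z\notin D$ it uses Lemma~\ref{lem:U}(ii) and \eqref{eq:gam}.

The function $\EE\log\|T(n,t;\cdot)\|$ is subharmonic in the whole plane, including $\Sigma$.
By Lemma~\ref{lem:U}(i) and averaging, it is $\lesssim A$ on $\partial\mathcal B_e$, and hence throughout $\mathcal B_e$.
Lemma~\ref{lem:U}(i) and averaging once more give $\EE|U(n,t;z)|\lesssim A$ at the core points in $\mathcal B_e$.
Insert this in \eqref{eq:four}.
\end{proof}

It remains to show that there is something to transport.

\begin{lem}\label{lem:signal}
Let $z\le10$ be real, and suppose $d=z-\max\{E:\Delta(E)=2+3\mu^2\}$ is positive. Then
\[
|f(0,z)|\ge\frac{c\mu^2}{q\sqrt{\Delta(z)^2-4}}-\frac{Ch}{d^2}.
\]
\end{lem}
\begin{proof}
Both $H_\theta$ and $H_\theta^0$ have norm at most $z-d$.
The $(0,0)$ entries of their $m$-th powers involve only sites in $[-m,m]$, so they differ by at most $Chm^2(z-d)^{m-1}$.
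Expanding the logarithm, we may replace $H_\theta$ by $H^0_\theta$ in $f(0,z)$ at a cost of $Ch/d^2$.
Since $e^{-2\pi iq\theta}$ has period $1/q$, we may then average the diagonal entry over a period.
By the Thouless formula this average is $q^{-1}\operatorname{arcosh}(\Delta(z)/2-\mu^2\cos2\pi q\theta)$.
One integration by parts bounds its Fourier coefficient as stated.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:neg}]
Suppose that the supremum in \eqref{eq:unb} is finite.
Fix a circle $\mathcal C\subset\Omega$ that encloses exactly the part of $\Sigma$ below $E_*$.
The flux of $f(t,\cdot)$ through $\mathcal C$ is $2\pi\EE[e^{-2\pi iq\theta}\Pi_\theta(t)_{00}]$.
By \eqref{eq:birk}, it stays within $Ch$ of its initial value.

By Lemma~\ref{lem:speed}(i), there is a Schwartz function $\phi$ with $\int(1+|s|)|\phi(s)|\,ds\lesssim1$ such that $\int\phi(s)e^{ivs}ds$ equals $1$ at $v=v_{e_+}$ and vanishes at $v=0$ and at every other $v_e$.
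Define
\[
\tilde f(z)=\int\phi(s)\,f\Big(\frac{s}{2\pi(q\alpha-p)},z\Big)\,ds .
\]
Since $\int\phi=0$, the flux of $\tilde f$ through $\mathcal C$ has modulus $\lesssim h$.
We will show that it has modulus $\gtrsim\mu^2$, which is a contradiction.

The branch of $\Delta^{-1}$ through $e_+$ is univalent off $(-\infty,-2]$, since all critical points of $\Delta$ are real.
So $w$ is a coordinate on a part of $\overline D$ near $e_+$, with range $\{|w|\le1,\ \Im w\ge\eta\}$.
Let $I_+$ be the segment of the core in this chart. It is the part of the core in $\mathcal B_{e_+}$.
Let $f_+$ be the bounded harmonic function in $D$ with boundary values $f(0,\cdot)$ on $I_+$ and $0$ elsewhere.

By Lemma~\ref{lem:transport}, $|\tilde f-f_+|\lesssim\mu^{4/3}$ on the core.
By \eqref{eq:gam} and \eqref{eq:bdry}, $|\tilde f-f_+|\lesssim\varepsilon\mu^2/\delta$ on the rest of $\partial D$.
This majorant has integral $\lesssim\varepsilon\mu^2$ over a period. Hence
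\begin{equation}\label{eq:close}
|\tilde f-f_+|\lesssim\varepsilon\mu^2\qquad\text{on a fixed neighborhood of }\mathcal C .
\end{equation}

Put $y=\sqrt\varepsilon$.
Let $\mathcal P(z,x)\,dx$ be the harmonic measure of $D$ at $z$ on the boundary segment $w=x+i\eta$ of the chart, and put $\mathcal P(z)=\mathcal P(z,0)$.
Suppose $z$ is outside the half-disc $|w-i\eta|<y/2$ of the chart.
The Green function of $D$ with pole $z$ is positive and harmonic in that half-disc and vanishes on its diameter.
By reflection, $\mathcal P(z,x)=\mathcal P(z)(1+O(\mu/y))$ on $I_+$.
Since $|f(0,\cdot)|\lesssim\mu$ on $I_+$,
\begin{equation}\label{eq:pole}
|f_+(z)-X\mathcal P(z)|\lesssim\mathcal P(z)\mu^3/y,\qquad X=\int_{I_+}f(0,\cdot)\,dx .
\end{equation}

Let $z_0$ be the real point with coordinate $w=iy$.
Lemma~\ref{lem:signal} applies at $z_0$ with $d\gtrsim y^2$ and gives $|f(0,z_0)|\gtrsim\mu^2/y$.
The boundary values of $f(0,\cdot)$ off the core contribute $\lesssim\varepsilon\mu^2/y$ at $z_0$.
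The contribution of the core outside $I_+$ is $\lesssim\mu^2$ on the arc $|w|=1$ of the chart and vanishes on its boundary segment. So it is $\lesssim\mu^2$ at $z_0$.
Therefore $|f_+(z_0)|\gtrsim\mu^2/y$.
As $\mathcal P(z_0)\le C/y$, estimate \eqref{eq:pole} gives $|X|\gtrsim\mu^2$.

We have $\mathcal P(\infty)=1/(2\pi q)$, so $\mathcal P$ is comparable to $1/q$ near $\mathcal C$ by Harnack's inequality.
The Green function $g_D=(\Im w-\eta)/q$ of $D$ tends to $\gamma$ near $\mathcal C$, so its flux tends to $2\pi N(E_*)>0$.
For small $c$, the function $\mathcal P-cg_D/q$ is nonnegative on $\mathcal C$ and vanishes on the part of $\partial D$ inside $\mathcal C$. Its flux is therefore nonnegative.
So the flux of $\mathcal P$ is at least $c'/q$.
By \eqref{eq:close} and \eqref{eq:pole}, $|\tilde f-X\mathcal P|\lesssim\varepsilon\mu^2$ near $\mathcal C$, and the same bound holds for the gradient.
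Thus the flux of $\tilde f$ has modulus $\gtrsim\mu^2$. This proves \eqref{eq:unb}.

Finally, suppose that $\sum_k\gamma_k<\infty$, and write $T_n=T(n,0;\cdot)$ for $n\ge2$.
For $s,s'\in[-1,1]$, the polynomial $(1,s')T_n(1,s)^T$ is the characteristic polynomial of $H_\theta|_{[0,n)}$ with its two end entries modified.
Its zeros lie in $[-5,5]$, at most four in each component of $\R\setminus\Sigma$.
The integral of its log-modulus against $N$ is the sum of $\gamma$ over its zeros, hence at most $C$.
Integrating over $s,s'$ gives $\int\log\|T_n\|\,dN\le C$.

Fix a real $z\in(\max\Sigma,5)$ with $\gamma(z)<\sigma$.
The function $\log\|T_n\|-n\gamma$ is subharmonic in $\Omega$ and has nonnegative boundary values.
By Harnack's inequality for its harmonic majorant, it is at most $C$ on a disc about $z$, for all $n$ and $\theta$.
Lemma~\ref{lem:U}(i) and the mean value property on this disc give $U(n,0;z)-n\gamma(z)\le C$.
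The left side has mean zero in $\theta$, so its $L^1$ norm is at most $2C$.
Now \eqref{eq:birk} gives $|f(0,z)|\le Ch$.
But $\Delta(z)=e^{q\gamma(z)+o(q)}$, so Lemma~\ref{lem:signal} gives $|f(0,z)|\gtrsim\varepsilon\mu^2$.
This contradicts $h\le\varepsilon^4\mu^2$.
\end{proof}

\end{document}
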